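\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{Distance Oracles for Planar Graphs with Optimal Query Time at Every Precision}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the query time of distance oracles of near-linear size for edge-weighted undirected planar graphs. For $n^{-O(1)}\le\epsilon<1$, we give a $(1+\epsilon)$-approximate oracle with query time $O(1+\log(1/\epsilon)/\log\log n)$. Its space is $O(n)$, with no dependency on $\epsilon$, when $\epsilon\ge 2^{-\log^{\delta}n}$ for an absolute constant $\delta>0$, and $n\log^{O(1)}(1/\epsilon)$ otherwise. We also give an exact oracle with query time $O(\log n/\log\log n)$ and space $n\log^{O(1)}n$. A cell-probe lower bound shows that both query times are optimal for space $n\log^{O(1)}n$.
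\end{abstract}

\section{Introduction}\label{sec:Intro}
Let $G$ be an edge-weighted undirected planar graph with $n$ vertices. A $(1+\epsilon)$-approximate distance oracle of $G$ takes two vertices $u,v$ and returns a number between $d_G(u,v)$ and $(1+\epsilon)d_G(u,v)$. Thorup~\cite{Thorup} and Klein~\cite{Klein} gave oracles with space $O(\epsilon^{-1}n\log n)$ and query time $O(1/\epsilon)$. Wulff-Nilsen~\cite{WN} was the first to bring the product of the two below $n\log n$ for arbitrary weights. His oracle has space $O(n(\log\log n)^2)$ and query time $O((\log\log n)^3)$, with a further factor of up to about $1/\epsilon^2$ in each.

Later work has treated $n$ and $\epsilon$ separately. Le and Wulff-Nilsen~\cite{LW} obtained space $O(n/\epsilon^2)$ and query time $O(1/\epsilon^2)$, which settles the case of fixed $\epsilon$. Le~\cite{Le} obtained query time $\log^{2+o(1)}(1/\epsilon)$, with space $O(n\log n\,(\epsilon^{-o(1)}+\log^*n))$. At the far end of the range are the exact oracles of Charalampopoulos et al.~\cite{JACM}. They have space $n^{1+o(1)}$ and query time $\log^{2+o(1)}n$, or space $n\log^{2+o(1)}n$ and query time $n^{o(1)}$.

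We improve these bounds and find the best possible query time over the whole range.
\begin{theorem}\label{Thm:Main}
There is a constant $c$ with the following property. Let $G$ be an undirected planar graph with $n$ vertices and non-negative edge weights. For $n^{-O(1)}\le\epsilon<1$, $G$ has a $(1+\epsilon)$-approximate distance oracle with
\[
\text{query time }\ O\Big(1+\frac{\log(1/\epsilon)}{\log\log n}\Big)\qquad\text{and space }\ O\Big(n+\frac{n\log^c(1/\epsilon)}{\sqrt{\log n}}\Big).
\]
If the weights are integers of $O(\log n)$ bits, $G$ has an exact distance oracle with query time $O(\log n/\log\log n)$ and space $O(n\log^cn)$.
\end{theorem}
\begin{theorem}\label{Thm:Lower}
Let $1/n\le\epsilon<1$. A deterministic $(1+\epsilon)$-approximate distance oracle for $n$-vertex undirected planar graphs with $O(\log n)$-bit integer weights that uses $n\log^{O(1)}n$ cells of $O(\log n)$ bits must probe $\Omega(\log(1/\epsilon)/\log\log n)$ cells on some query. In particular, an exact oracle of this size needs $\Omega(\log n/\log\log n)$ probes.
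\end{theorem}
Space is counted in words. Queries are deterministic, their time bounds are worst-case, and no hidden constant depends on $\epsilon$. For $\epsilon\ge2^{-(\log n)^{1/(2c)}}$, the oracle has both linear space and optimal query time. For smaller $\epsilon$, the query time is still optimal, but the space may exceed $n$ by a factor $\log^{O(1)}(1/\epsilon)$. Preprocessing takes expected polynomial time, which is slower than in~\cite{LW,MP}.

Most of the work goes into the exact oracle. We reduce a query to $O(1)$ problems of the form: find the vertex $p$ on a given face that minimizes $f_u(p)+g_v(p)$, where $f_u$ and $g_v$ are distances in planar graphs. We search for $p$ in a tree of intervals of degree $\log^{\Omega(1)}n$. Each step down the tree has two phases. The first narrows the children of an interval to $O(1)$ candidates in constant time. On its own, this would let the number of candidates grow exponentially with the depth; a similar branching causes the factor $2^m$ in the query time of the $m$-level oracle of Long and Pettie~\cite{LP,JACM}. The second phase prevents the growth. Using only what is known about $f_u$ and $g_v$ \emph{inside} an interval, it either discards all but one child or discards everything \emph{outside} the interval.

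\subsection{Related work}
Kawarabayashi, Klein, and Sommer~\cite{KKS} have space $O(n)$ for every $\epsilon$, with query time $O(\epsilon^{-2}\log^2n)$. Query times $O(1)$ and $O(\log(1/\epsilon))$ are known with space superlinear in $n$ and at least polynomial in $1/\epsilon$~\cite{GX,CS}. Tree covers give another optimal oracle for fixed $\epsilon$~\cite{Cover}. Mozes and Prigan~\cite{MP} construct the oracles of~\cite{JACM} in $n^{1+o(1)}$ time.

We use several known ideas. Planar Voronoi diagrams come from Cabello~\cite{Cabello} and were brought to distance oracles in~\cite{CDW}. The order of their cells along a shortest path separator was used by Boneh et al.~\cite{Boneh}. Lemma~\ref{Lem:Unimodal} is the non-alternation property of Li and Parter~\cite{LiParter}; see Zheng and Prigan~\cite{ZP} for a weighted form. Lemma~\ref{Lem:Patterns} is the counting argument behind multiple-source shortest paths~\cite{MSSP,Das}. Section~\ref{sec:Approx} combines weight scaling~\cite{KST,LW} with Le's use of approximate distance patterns and of exact oracles on small pieces~\cite{Le}. The lower bound uses the digital segments of Christ, P\'alv\"olgyi, and Stojakovi\'c~\cite{CPS} and a cell-sampling argument modeled on P\u{a}tra\c{s}cu's bound for butterfly graphs~\cite{Patrascu}.

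\subsection{Organization of the paper}
Section~\ref{sec:Prelim} fixes notation and defines the minimization problem. Sections~\ref{sec:PhaseI} and~\ref{sec:PhaseII} give the two phases. We build the exact oracle in Section~\ref{sec:Exact} and the approximate oracle in Section~\ref{sec:Approx}. Theorem~\ref{Thm:Lower} is proved in Section~\ref{sec:Lower}, and Section~\ref{sec:Concl} lists what remains open.

\section{Preliminaries}\label{sec:Prelim}
We use the Word-RAM with words of $\Theta(\log n)$ bits. Input weights are floating-point numbers of $O(1)$ words. We may assume that graphs are simple and connected and that $n$ exceeds a suitable constant. Nearest common ancestors and level ancestors in a tree are found in constant time with linear space~\cite{BF}.

Graphs are triangulated with \emph{pseudo-edges}, which have infinite weight. Let $T$ be a rooted spanning tree of a plane graph. A \emph{root path} is a path of $T$ that starts at the root. The non-tree edges form a spanning tree $T^*$ of the dual. If $Z$ consists of some non-tree edges and the root paths to their ends, then the faces of $Z$ are open disks, and they correspond to the components of $T^*$ without these edges.

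During preprocessing, we perturb weights slightly so that distinct edge sets have distinct weights. Shortest paths are then unique, and \emph{two shortest paths that intersect do so in a common subpath}.

Sections~\ref{sec:PhaseI}--\ref{sec:Exact} concern graphs with $O(N)$ vertices, where $N\le2^L$ and $\log\log n\le L=O(\log n)$. Put $t=\lfloor\log^\gamma n\rfloor$, for a constant $0<\gamma\le1/4$ chosen in Section~\ref{sec:Approx}. A quantity is \emph{small} if it is $(tL)^{O(1)}$ with an exponent independent of $\gamma$. For fixed $\gamma$, a small quantity is $t^{O(1)}$. Records are bit-packed, and pointers to them have $O(L)$ bits.

\subsection{Searching two sorted lists}
Give every bit string an independent random \emph{fingerprint} of $t$ bits. The next lemma runs the usual fingerprint search for a longest common prefix on $t$ pairs at once.
\begin{lemma}\label{Lem:Search}
Lists $\alpha_1\le\dots\le\alpha_t$ and $\beta_1\ge\dots\ge\beta_t$ of non-negative $O(L)$-bit integers can be preprocessed separately, each into a small number of bits, so that the largest $i^*$ with $\alpha_{i^*}\le\beta_{i^*}$ (or $i^*=0$ if there is none) is found in $O(\log t)$ time. With probability at least $1-2^{-t/2}$ over the fingerprints, the time is $O(1)$. All lists share tables of size $o(n)$.
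\end{lemma}
\begin{proof}
Replace $\alpha_i$ by $2\alpha_i$ and $\beta_i$ by $2\beta_i+1$. Let $\ell_i$ be the length of their longest common prefix. The intervals $[\alpha_i,\beta_i]$, $i\le i^*$, are nested, and so are the intervals $[\beta_i,\alpha_i]$, $i>i^*$. Hence $\ell_i$ is non-decreasing up to $i^*$ and non-increasing from $i^*+1$ on. Let $\ell=\max_i\ell_i$ and consider the indices with $\ell_i=\ell$. For these, bit $\ell+1$ of $\alpha_i$ tells whether $\alpha_i<\beta_i$. If this holds for one of them, the last such index is $i^*$. Otherwise the first of them is $i^*+1$.

We find $\ell$ by a $t$-ary search over the $O(L)$ lengths, which has $O(1)$ rounds. For each node of this search, a list stores the fingerprints of the prefixes of its $t$ entries at the $t$ lengths tested there. A round is one table lookup on two such strings of $t^3$ bits. For each length, a list also stores the $t$ fingerprints and the $t$ next bits, so one more lookup gives $i^*$. The tables have size $2^{O(t^3)}=o(n)$. We check the result with two comparisons and use binary search if it is wrong. That requires a collision among $O(tL)$ pairs of prefixes.
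\end{proof}
Only the stored fingerprints are needed by a query. With a constant list $\beta$ and a $t$-ary search tree, $O(1)$ such searches find the predecessor of a preprocessed key in a set of small size. We count a search as constant time until Section~\ref{subsec:ExactBounds}, where the fingerprints are fixed.

\subsection{Instances and patterns}
An \emph{instance} consists of two undirected weighted graphs $H_1,H_2$, each drawn without crossings in a disk. Each has $k$ vertices of degree one, its \emph{sites} $1,\dots,k$, which lie on the boundary of the disk in this cyclic order. Some of the other vertices are \emph{terminals}. For terminals $u$ of $H_1$ and $v$ of $H_2$, let
\[
f_u(p)=d_{H_1}(u,p),\qquad g_v(p)=d_{H_2}(v,p).
\]
The \emph{winner} of $(u,v)$ is the site that minimizes $f_u+g_v$. We perturb $H_1$ and $H_2$ as one graph, so the $k$ values of $f_u+g_v$ are distinct. To \emph{close} $H_2$ is to join consecutive sites by pseudo-edges, forming an outer cycle, and to triangulate the inner faces.

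Let $J$ be an interval of sites. The \emph{pattern} of a function on $J$ is its restriction to $J$, up to an additive constant. We write $x$ for patterns of the $f_u$ and $y$ for patterns of the $g_v$, and $u\in x$, $v\in y$ if the terminals have these patterns. The site of $J$ that minimizes $f_u+g_v$ depends only on $(x,y)$. We call it the \emph{local winner}.

A function $h$ on a cyclic sequence is \emph{unimodal} if there are no $p_1,p_2,p_3,p_4$ in cyclic order with $\max\{h(p_1),h(p_3)\}<\min\{h(p_2),h(p_4)\}$. A \emph{source} is a new vertex $z$ inside a triangle of the closed graph $H_2$, with edges of arbitrary real weights directed from $z$ to the corners. It defines a function $g_z$ in the same way as a terminal.
\begin{lemma}\label{Lem:Unimodal}
If $v$ is a terminal and $z$ is a terminal or a source, then $g_v-g_z$ is unimodal. So is $f_u-f_{u'}$ for terminals $u,u'$.
\end{lemma}
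\begin{proof}
The function $h=d(v,\cdot)-d(z,\cdot)$ is non-decreasing along shortest paths from $v$ and non-increasing along shortest paths from $z$. Suppose that $h(p_1),h(p_3)<\theta<h(p_2),h(p_4)$. Then $h<\theta$ on the paths from $v$ to $p_1,p_3$, and $h>\theta$ on the paths from $z$ to $p_2,p_4$. These two connected sets are disjoint, which is impossible in a disk.
\end{proof}
\begin{lemma}\label{Lem:Patterns}
Over the intervals of a partition of the sites, the total number of patterns is $O(|H_1|+|H_2|)$.
\end{lemma}
\begin{proof}
An interval with one site has one pattern in each graph. For a longer interval $J$, a terminal has the same pattern as the last common vertex $q$ of its shortest paths to $J$. The shortest paths from $q$ to some two consecutive sites of $J$ start with different edges. By planarity, the sites reached from $q$ through a given first edge form a cyclic interval. So $q$ arises for at most $\deg(q)$ intervals.
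\end{proof}
An \emph{interval tree} has the set of all sites as its root and all leaves at the same depth. The children of a node partition it into at most $t$ intervals. Each node has its own fingerprints.

\section{The First Phase}\label{sec:PhaseI}
Fix an inner node $J$ of an interval tree. The purpose of this section is the following lemma.
\begin{lemma}\label{Lem:PhaseI}
With a small number of bits for each pattern on $J$, we can find for any $(x,y)$, in $O(1)$ time, $O(1)$ children of $J$, one of which contains the local winner.
\end{lemma}

\subsection{Regions}
Attach to $H_2$ one more vertex $s$ of degree one, between sites $k$ and $1$, and close the graph with $s$ on the outer cycle. Call the result $H$ and write $d$ for its distances. Represent each pattern $y$ by a new leaf, also called $y$, that is attached to a terminal $v\in y$ and drawn inside a triangle.

For a pattern $x$ and a vertex $q$, let $\phi(q)=\min_{p\in J}(x(p)+d(p,q))$. The \emph{$x$-path} of $q$ is the shortest path to $q$ from the minimizing site. The \emph{color} of $q$ is the index, in $\{1,\dots,t\}$, of the child that contains this site. A prefix of an $x$-path is an $x$-path, so $x$-paths of different colors are disjoint. We must find $O(1)$ candidates for the color of $y$.

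Let $T$ consist of the shortest paths from $s$ to the non-sites and the outer path $s,1,\dots,k$. The outer face is a leaf of $T^*$, and the rest of $T^*$ has degree at most three. Split the rest recursively by deleting edges, down to single triangles. By alternately balancing the number of triangles and the number of incident deleted edges, as in~\cite{Thorup,WN}, we get depth $O(L)$ and $O(1)$ deleted edges incident to each part. The parts are the \emph{regions}.

For a region $R$, let $Z_R$ consist of the outer cycle, the deleted edges incident to $R$, and the root paths to their ends. Then $R$ is a face of $Z_R$. We regard it as a closed disk, cut open along $Z_R$. Its \emph{corners} are the occurrences on its boundary of $s$, of ends of non-tree edges of $Z_R$, and of vertices of degree at least three in $Z_R$. They divide the boundary into $O(1)$ \emph{sides}. A side is a non-tree edge, a part of the outer cycle, or a part of a shortest path from $s$. In the last case, it is \emph{proper}.

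The \emph{landmarks} of $x$ are the triangles with three colors and the at most $t+1$ triangles on outer edges that leave a child of $J$. There are $O(t^3)$ landmarks. Indeed, each color class becomes connected if we join the starting sites of its $x$-paths to a new vertex outside the disk. Three triangles with the same three colors would therefore give a $K_{3,3}$ minor.

\subsection{The structure along a side}
Fix a region $R$ and a proper side $S$. In this subsection, $x$ and $x'$ are patterns with no landmark in $R$. Let $\hat S$ be the root path that ends with $S$. Cutting $H$ open along $\hat S$ gives the \emph{slit disk}. Its boundary contains two \emph{banks} of $S$: the \emph{inner} bank, which is the side of $R$ in question, and the \emph{outer} bank.

An interior vertex $a$ of $S$ is an \emph{arrival} if its $x$-path meets $\hat S$ only in $a$. The arrival is inner or outer according to the bank that the path reaches. Orient $S$ from low to high so that, in the slit disk, paths from sites $p<p'$ to points $a>a'$ of the outer bank must meet. The colors of outer arrivals are then non-decreasing along $S$. We call them the \emph{outer colors} of $x$.

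An $x$-path \emph{crosses} $S$ if it meets $\hat S$ only in the interior of $S$, arrives on the outer bank, and departs on the inner bank. We say that $y$ \emph{enters through} $S$ for $x$ if its $x$-path crosses $S$ and then stays in the disk $R$. In that case, its \emph{gap} is the maximal open interval of $S$ that contains its arrival and no inner arrival. The gap also contains the point of departure, since an $x$-path contains at most one arrival.

\begin{lemma}\label{Lem:Gap}
For each $y$, some edge of $S$ lies in the gaps of $y$ for all $x$ for which $y$ enters through $S$.
\end{lemma}
\begin{proof}
Gaps are intervals, so it suffices to show that any two intersect. Suppose the gaps for $x$ and $x'$ do not. Let $b$ and $b'$ be the points of departure. Then, say, $b<a\le a'<b'$, where $a$ is an inner arrival for $x$ and $a'$ is one for $x'$.

The $x$-path of $a$ is disjoint from the shortest path from $b$ to $y$, since otherwise it would contain $b$. It separates $b$ from $b'$ on the inner bank of the slit disk. Hence it meets the shortest path from $b'$ to $y$, in a vertex $q$ that is not on the $x$-path of $y$. We have
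\[
\phi(b)+d(b,y)<\phi(q)+d(q,y),\qquad \phi(q)+d(q,a)=\phi(a)\le\phi(b)+d(b,a).
\]
Add these and add $d(b',q)$ to both sides. This gives $d(b,y)+d(b',a)<d(b',y)+d(b,a)$. By symmetry, $d(b',y)+d(b,a')<d(b,y)+d(b',a')$. Thus $d(b',a)+d(b,a')<d(b,a)+d(b',a')$, which is false for points $b<a\le a'<b'$ of a shortest path.
\end{proof}

Suppose that an $x$-path crosses $S$ and later meets $Z_R$ again. Its part from the departure to the next vertex of $Z_R$ is a \emph{chord}. A chord runs through the interior of $R$ and ends outside $\hat S$. It splits $R$ into a \emph{low} and a \emph{high} part, named after the end of $S$ that they contain. Number the boundary vertices of $R$ outside $S$ by $1,2,\dots$, starting next to the low end of $S$. The \emph{end} of a chord is the number of its last vertex.

\begin{lemma}\label{Lem:Chords}
Let $P$ be a chord for $x$ with color $i$ and end $e$. Let $P'$ be a chord for $x'$ with color $i'<i$ and end $e'$. If $y$ is in the high part of $P$ and in the low part of $P'$, then $e<e'$.
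\end{lemma}
\begin{proof}
Suppose $e'\le e$, and let $P,P'$ start at $b,b'$. If $b'\le b$, neither end of $P'$ is strictly in the high part of $P$. The position of $y$ forces $P'$ to enter that part. So $P'$ leaves $P$ and returns to it, which is impossible for shortest paths.

If $b'>b$, the chords share a vertex outside $\hat S$. The $x$-path and the $x'$-path that contain them also share a vertex no later than their departures. This is clear if they meet on $S$. Otherwise the $x'$-path, which starts at the smaller site, arrives at the higher point, so they meet before arriving. The two paths coincide between the two shared vertices. This gives $b=b'$, a contradiction.
\end{proof}

\begin{lemma}\label{Lem:Middle}
Let $i<j<l$ be consecutive outer colors of $x$, and suppose that an interval of $S$ without inner arrivals contains outer arrivals of all three. Then there is a chord of color $j$.
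\end{lemma}
\begin{proof}
Consider the last outer arrival of color $i$ and the first of color $l$. All arrivals between them have color $j$. Each vertex between them gets its color along $S$ from the nearest arrival on one side. So these vertices have colors $i,j,l$ in this order. Let $K$ be the subpath of color $j$.

The $x$-paths of the two arrivals enclose a part $D$ of the slit disk. It contains the sites of child $j$, and it meets the cut only in the outer bank between the two arrivals. Hence an $x$-path of color $j$ meets $\hat S$ only in $K$, and it can leave $D$ only by crossing $S$.

Start at the edge of $S$ with colors $i,j$ and walk through the triangles of $R$, always crossing an edge with colors $i,j$. As $R$ has no triangle with three colors, the walk ends at another boundary edge of $R$. Let $q$ be the end of this edge with color $j$. The ends with color $j$ of the edges that we crossed form a walk in the slit disk, from the inner bank of $K$ to $q$. It avoids the colors $i$ and $l$, so it stays outside $D$. If $q$ were in $K$, it would thus be on the inner bank, and the last edge would be the first. So $q$ lies in $Z_R$, outside $\hat S$ and outside $D$. Its $x$-path crosses $S$ and contains a chord.
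\end{proof}

\subsection{Preprocessing}
Number the triangles in the leaf order of the decomposition. For each $x$, the landmarks and the maximal regions without landmarks partition this order into $O(t^3L)$ intervals. We store these with $x$ for predecessor search, along with the colors of each landmark. For each such region $R$, we store the colors of its corners. For each side of $R$ on the outer cycle, we store the child of $J$, if any, that contains its sites; there is at most one, by the choice of landmarks.

For each proper side $S$ of $R$, we store with $x$ the outer colors and the position of the first outer arrival of each. We choose one chord of each color that has one, and we store these \emph{chord colors}. We also store the list $\alpha$, where $\alpha_i$ is the end of the chosen chord with the largest color at most $i$, or $0$ if there is none. The chosen chords are disjoint and start in the order of their colors, so $\alpha$ is non-decreasing.

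With $y$, we store the number of its triangle. For each of the $O(L)$ regions that contain $y$ and each proper side, we store the position of the edge from Lemma~\ref{Lem:Gap} and a list $\beta$. Here $\beta_i$ is the largest end of a chord, for any $x$, that has color at least $i$ and has $y$ in its high part. If there is none, $\beta_i=0$. This list is non-increasing. All keys and lists are prepared for Lemma~\ref{Lem:Search}. Each pattern uses a small number of bits.

\subsection{Query}
Search for the triangle of $y$ among the intervals of $x$. If it is a landmark, output its colors. Otherwise we get a region $R$ that contains $y$ and no landmark. Output the colors stored for its corners and its sides on the outer cycle. Then do the following for each proper side $S$.
\begin{enumerate}
\item Locate the stored edge of $y$ among the first outer arrivals of $x$. Output the three nearest outer colors in each direction.
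\item Find $i^*$ for $\alpha$ and $\beta$. Take the three largest chord colors at most $i^*$ and the three smallest above $i^*$. Output them and their neighbors in the list of outer colors.
\end{enumerate}

To show correctness, let $y$ have color $j$. If its $x$-path contains a corner or starts on the boundary of $R$, then $j$ is output. Otherwise the path starts outside $R$ and meets its boundary only in interiors of proper sides. Consider the last such contact at which it changes bank. It shows that $y$ enters through some proper side $S$.

If the gap contains outer arrivals of at most two colors, step~1 outputs $j$ by Lemma~\ref{Lem:Gap}. Otherwise, by Lemma~\ref{Lem:Middle}, $j$ or a neighboring outer color is a chord color. Let $j^-$ be the largest chord color below $j$, or $0$, and let $j^+$ be the smallest above $j$, or $t$. The $x$-path of $y$ avoids chords of other colors. So $y$ is in the high part of the chord of color $j^-$ and in the low part of the chord of color $j^+$, when these exist. The first fact gives $\alpha_{j^-}\le\beta_{j^-}$. The second gives $\alpha_{j^++1}>\beta_{j^++1}$ if $j^+<t$, by Lemma~\ref{Lem:Chords}. Hence $j^-\le i^*\le j^+$, and step~2 outputs $j$. This proves Lemma~\ref{Lem:PhaseI}.

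\section{The Second Phase}\label{sec:PhaseII}
Split $J$ into two non-empty intervals $A$ and $B$, and let $C$ be the set of all other sites. The patterns on $J$ do not determine the values on $C$. Still, they suffice to exclude one of the three sets.
\begin{lemma}\label{Lem:PhaseII}
With $O(L)$ bits for each pattern on $J$, we can name for any $(x,y)$, in $O(1)$ time, one of $A,B,C$ that contains the winner of no pair $(u,v)$ with $u\in x$ and $v\in y$.
\end{lemma}
If $C$ is empty, we name $C$, so assume it is not. For $X\in\{A,B,C\}$, let $\mu_X(u,v)=\min_{p\in X}(f_u(p)+g_v(p))$. We say that $X$ is \emph{first} or \emph{last} for $(u,v)$ if $\mu_X$ is the smallest or the largest of the three. Whether $A$ \emph{beats} $B$, that is, whether $\mu_A<\mu_B$, depends only on $(x,y)$.

\subsection{Preprocessing}
\paragraph{Step 1: centers.} For each terminal $u$, there is a source $z_u$ with
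\[
\mu_A(u,z_u)=\mu_B(u,z_u)=\mu_C(u,z_u)=0.
\]
To see this, label each vertex $q$ of $H_2$ by the set that contains the site attaining $\phi(q)=\min_p(f_u(p)+d_{H_2}(p,q))$. Adding a large constant to all edges at the sites changes no pattern and no winner, so we may assume that each site is labeled by its own set. By Sperner's lemma, the closed graph has a triangle with three labels. Put $z_u$ in it, with an edge of weight $-\phi(q)$ to each corner $q$. Then $f_u+g_{z_u}\ge0$, with equality at one site in each set. We call $z_u$ a \emph{center} of the pattern $x$ of $u$. Since $A$ and $B$ are tied for $(u,z_u)$, no terminal has the same pattern on $J$ as $z_u$.

\paragraph{Step 2: keys.} Insert three points $l,m,r$ so that the cyclic order is $l,A,m,B,r,C$. Extend all $g_v$ and $g_{z_u}$ to each new point by copying the value at an adjacent site of $J$. Let $J^+$ be the sequence $l,A,m,B,r$.

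We now break ties. A \emph{move} takes adjacent points $p,p'$ of $J^+$ and a number $0<\eta<1$, and replaces $g(p)$ by $(1-\eta)g(p)+\eta g(p')$ in every function $g$. It preserves unimodality of differences, as it inserts an intermediate value between two neighbors and deletes one of them. Suppose that a difference is not constant on $J^+$ but takes some value twice there. Then a point $p$ with that value has a neighbor $p'$ with another value. For all but finitely many $\eta$, the move removes a tie and creates no tie on $J^+$ in any difference. We repeat this, with each $\eta$ so close to $0$ that all strict inequalities between values of an original difference survive. Let $\tilde g$ be the result for $g$. Then $\tilde g-\tilde g'$ is injective on $J^+$ whenever $g$ and $g'$ have different patterns.

The \emph{keys} of $g$ are
\[
\kappa_A(g)=-\tilde g(r),\qquad\kappa_B(g)=-\tilde g(l),\qquad\kappa_C(g)=-\tilde g(m).
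\]
Up to a common constant, they depend only on the pattern of $g$. For $g,g'$ with different patterns, the three numbers $\kappa_X(g)-\kappa_X(g')$ are distinct. We say that $g-g'$ has \emph{type} $(X,Y)$ if the number is largest for $X$ and smallest for $Y$. Keys and types for the functions $f_u$ are defined in the same way.

\begin{lemma}\label{Lem:Type}
Let $v$ be a terminal and $z$ a terminal or a center. If $g_v-g_z$ has type $(X,Y)$, then for every $u$,
\[
\mu_X(u,v)-\mu_Y(u,v)\ge\mu_X(u,z)-\mu_Y(u,z).
\]
The same holds for two terminals of $H_1$, with the roles of the graphs exchanged.
\end{lemma}
\begin{proof}
Each key is taken at the point opposite to its set, so by symmetry we may assume that the type is $(A,B)$. Then $\tilde h=\tilde g_v-\tilde g_z$ satisfies $\tilde h(l)>\tilde h(m)>\tilde h(r)$. Let $a\in A$ and $b\in B$. Unimodality at $l,a,m,r$ gives $\tilde h(a)\ge\tilde h(m)$, and at $l,m,b,r$ it gives $\tilde h(m)\ge\tilde h(b)$. So every value of $g_v-g_z$ on $A$ is at least every value on $B$, and the inequality follows.
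\end{proof}
In particular,
\begin{equation}\label{eq:Center}
\text{if $g_v-g_{z_u}$ has type $(X,Y)$, then }\mu_X(u,v)>\mu_Y(u,v).
\end{equation}

\paragraph{Step 3: what is stored.} Every pattern stores the three differences of its keys. A pattern $x$ also stores them for four of its centers: those that minimize and maximize $\kappa_C-\kappa_A$ and $\kappa_C-\kappa_B$. Finally, every pattern stores one threshold for $\rho=\kappa_A-\kappa_B$, defined below. These numbers are only compared, so we replace them by ranks of $O(L)$ bits.

\subsection{Query}
Given $(x,y)$, compute the type of $y-g_z$ for the four stored centers $z$ of $x$.

\paragraph{Case 1, some type is $(A,B)$ or $(B,A)$:} By~\eqref{eq:Center}, we know whether $A$ beats $B$. We name the loser.

\paragraph{Case 2, all four types are $(C,\cdot)$:} By the choice of the stored centers, the same holds for all centers of $x$. By~\eqref{eq:Center}, $C$ is first for no $u\in x$, $v\in y$. We name $C$.

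\paragraph{Case 3, all four types are $(\cdot,C)$:} In the same way, $C$ is last for no $u\in x$, $v\in y$. We name $B$ if $\rho(y)$ is below the threshold of $x$, and $A$ otherwise.

\paragraph{Case 4, otherwise:} Types $(C,\cdot)$ and $(\cdot,C)$ both occur. So for every $v\in y$, there is a $u\in x$ for which $C$ is not first, and one for which $C$ is not last. We name $B$ if $\rho(x)$ is below the threshold of $y$, and $A$ otherwise.

\medskip
It remains to show that correct thresholds exist. Suppose that $A$ beats $B$ for $(x,y)$, that $B$ beats $A$ for $(x,y')$, and that $\rho(y)>\rho(y')$. The type of $y-y'$ is $(A,B)$, $(A,C)$, or $(C,B)$. Lemma~\ref{Lem:Type} excludes $(A,B)$. For the other two types, it gives the following for all $u\in x$, $v\in y$, $v'\in y'$.
\begin{itemize}
\item Type $(A,C)$: \emph{if $C$ is not first for $(u,v)$, it is last for $(u,v')$.} Indeed, $\mu_A<\mu_C$ for $(u,v)$, so $\mu_B<\mu_A<\mu_C$ for $(u,v')$.
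\item Type $(C,B)$: \emph{if $C$ is not first for $(u,v')$, it is last for $(u,v)$.} Indeed, $\mu_B<\mu_C$ for $(u,v')$, so $\mu_A<\mu_B<\mu_C$ for $(u,v)$.
\end{itemize}

Fix $x$ and consider the patterns $y$ that lead to Case~3. Ignore those for which $C$ is always first, since either answer is correct for them. For any two of the others, both statements above are false. So among them, each $y$ for which $A$ beats $B$ has smaller $\rho$ than each $y$ for which $B$ beats $A$. This gives the threshold of $x$.

Now fix $y$ and $v\in y$, and exchange the roles of the graphs. Suppose that $A$ beats $B$ for $(x,y)$, that $B$ beats $A$ for $(x',y)$, and that $\rho(x)>\rho(x')$. The first statement becomes: if $C$ is not first for $(u,v)$ with some $u\in x$, then it is last for $(u',v)$ with every $u'\in x'$. The second is the same with $x$ and $x'$ exchanged. Both are false if $x$ and $x'$ lead to Case~4. This gives the threshold of $y$ and proves Lemma~\ref{Lem:PhaseII}.

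\subsection{Combining the phases}
\begin{lemma}\label{Lem:Descent}
\emph{(a)} For an interval tree of height $h$, we can find in $O(1+h)$ time $O(1)$ leaves, one of which contains the winner of $(u,v)$. We store a small number of bits for each terminal and for each pattern at each node.

\emph{(b)} If the weights are $O(L)$-bit integers, we can compute $\min_p(f_u(p)+g_v(p))$ in $O(L/\log t)$ time, with a small number of bits for each vertex of the instance.
\end{lemma}
\begin{proof}
Each terminal points to its pattern at the root, and each pattern points to its restrictions to the children. We prepare Lemma~\ref{Lem:PhaseI} at each inner node, and Lemma~\ref{Lem:PhaseII} for each split between consecutive children. Let $K=O(1)$ bound the output size in Lemma~\ref{Lem:PhaseI}.

At each depth, we keep at most $K$ nodes, one of which contains the winner. For each such node $J$, the first phase gives at most $K$ children. While two of them remain, we apply the second phase to a split between them. If it names $A$ or $B$, we drop the children in that set. If it names $C$, the winner is in $J$, and we go to the next depth with only the remaining children of $J$. If $C$ is never named, each node keeps at most one child. In both cases at most $K$ nodes remain, and the one that contains the winner is not dropped. This proves (a).

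For (b), take a balanced tree whose leaves are single sites. Lemma~\ref{Lem:Patterns} bounds the number of patterns at each depth. Each terminal stores its distance to site $1$. For each child, a pattern stores its value at the first site of the child minus its value at the first site of the node. Rounding removes the perturbation from these numbers. Summing them during the descent gives $f_u+g_v$ at the $O(1)$ final sites.
\end{proof}

\section{Obtaining the exact distance}\label{sec:Exact}
\begin{lemma}\label{Lem:Exact}
An undirected planar graph $G$ with $N\le2^L$ vertices and non-negative $O(L)$-bit integer weights has an exact oracle with a small number of bits per vertex and worst-case query time $O(L/\log\log n)$.
\end{lemma}
With $L=\lceil\log n\rceil$, this is the second part of Theorem~\ref{Thm:Main}. We can afford only $O(1)$ instances per query. The difficulty is that a shortest path may leave the smallest piece of a separator decomposition that contains its ends.

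\subsection{Preprocessing}
Perturb and triangulate $G$, let $T$ be a shortest path tree, and root $T^*$ at any face. Assign to each vertex $u$ an incident face $F_u$. For a face $F$, let $Y_F$ be the union of the root paths to its corners.

For a query $(u,v)$, let $P$ be the shortest path. Let $\mathcal S$ be a minimal subtree of $T^*$ that contains $F_u$, $F_v$, and at least one face incident to each non-tree edge of $P$. Then
\begin{equation}\label{eq:Tripod}
P\text{ meets }Y_F\text{ for every }F\in\mathcal S.
\end{equation}
Otherwise all faces incident to vertices of $P$ would lie in one component of $T^*-F$, contrary to minimality.

For a set $R$ of faces and $F\in R$, we define a structure $D(R,F)$ for the vertices $u$ with $F_u\in R$. Take $T$ and the real edges on faces of $R$, with their integer weights. Delete leaves and suppress vertices of degree two, except for the root and the corners of faces of $R$. This leaves $O(|R|)$ vertices. For each of the three root paths of $Y_F$, cut this graph open along the path. Form four instances, one for each choice of a bank for $H_1$ and a bank for $H_2$. Site $p$ is attached by an edge of weight $0$ to the $p$th vertex of the chosen bank. A terminal on the path is represented by its copy on that bank. We apply Lemma~\ref{Lem:Descent}(b) to these twelve instances, and $D(R,F)$ returns the least result.

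The result is the length of a walk from $u$ to $v$. It equals $d_G(u,v)$ if $\mathcal S\subseteq R$ and $P$ meets $Y_F$, because $P$ then lies in the graph and meets one of the three root paths in a single subpath.

Decompose $T^*$ into heavy paths, and build a balanced binary search tree on the faces of each heavy path $Q$. For $F\in Q$, let $I(F)$ be the subpath of $Q$ formed by the search subtree of $F$. Let $R(F)$ consist of $I(F)$ and the light subtrees that hang from it. Let $R(Q)$ consist of $Q$ and all its light subtrees. We build $D(R(F),F)$ for each face $F$. We also build a \emph{bottom structure} $D(R(Q),F)$ for each $Q$, where $F$ is its lowest face, and a \emph{root structure} $D(T^*,F)$, where $F$ is the root of $T^*$. Each face belongs to $O(L^2)$ of these sets.

The next lemma tells us how far $\mathcal S$ extends along a dual path.
\begin{lemma}\label{Lem:Locate}
Let $F_0,\dots,F_m$ be a path in $T^*$ on which $O(L)$ faces other than $F_0$ are marked. Let $R$ be a set of faces on the same side of the dual edge $F_0F_1$ as $F_0$. With a small number of bits per face of $R$, we can output $O(1)$ marked faces in $O(1)$ time for any query with $F_u,F_v\in R$, such that the following holds. If $P$ avoids $Y_{F_m}$ and $\mathcal S$ contains a marked face, then the last marked face in $\mathcal S$ is output.
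\end{lemma}
\begin{proof}
Let $e_i$ be the non-tree edge between $F_{i-1}$ and $F_i$. Let $C_i$ be its simple fundamental cycle, and call the vertex of $C_i$ nearest to the root of $T$ its \emph{apex}. The \emph{far side} of $C_i$ is the side that contains $F_i$. Let $F_j$ be the last face of the path in $\mathcal S$. Under the hypotheses, $1\le j<m$ by~\eqref{eq:Tripod}. We claim that $P$ uses $e_{j+1}$ and no other $e_i$.

Let $1\le i\le j$. By minimality of $\mathcal S$, $P$ has an edge strictly on the far side of $C_i$. This edge lies on a subpath $P'$ of $P$ that has its ends $a,b$ on $C_i$ and is otherwise strictly on the far side. No root path contains both $a$ and $b$, since $P'$ would then be a part of $C_i$. So $a$ and $b$ lie below the apex, one on each of the root paths to the ends of $e_i$. Now $P$ meets each of these root paths in a subpath, and $P'$ lies between the two subpaths. Therefore $P$ does not use $e_i$, and it avoids the root path to the apex.

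Take $i=j$. Draw a curve from the middle of $e_j$ through $F_j,\dots,F_m$ to a corner of $F_m$, and from there along $T$ to the apex. It stays in the closed far side of $C_j$, and its ends separate $a$ from $b$ on $C_j$. So $P'$ meets it. The part of the curve in $T$ is contained in $Y_{F_m}$ and the root path to the apex, both of which $P$ avoids. Thus $P$ uses some $e_i$ with $i>j$. By the choice of $j$, only $i=j+1$ is possible. This proves the claim.

Delete $e_1,\dots,e_m$ from $G$. The faces $F_0,\dots,F_m$ merge into one face, on which the left ends of the $e_i$ appear in order, and so do the right ends. Let $H_1$ and $H_2$ be copies of this graph, with one site for each real edge $e_i$. In $H_1$, attach the site to the left end of $e_i$, with the weight of $e_i$. In $H_2$, attach it to the right end, with weight $0$. Form a second instance with left and right exchanged. Both use the perturbed weights of $G$, and their own perturbation is much finer. By the claim and the uniqueness of $P$, the site of $e_{j+1}$ is the winner in one of them.

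The marks divide the sites into $O(L)$ intervals. We apply Lemma~\ref{Lem:Descent}(a) to a tree of height $O(1)$ with these intervals as leaves, and we output the last mark before each leaf found. There are $O(|R|)$ terminals, so each node has $O(|R|)$ patterns.
\end{proof}

For each heavy path $Q$, we apply the lemma with $R(Q)$ to the path from the top of $Q$ to the root of $T^*$. We mark the first face of each further heavy path on the way. For each $F\in Q$, we apply it twice with $R(F)$: to the path from the top of $I(F)$ to the root of $T^*$, and to the path from the bottom of $I(F)$ to the bottom of $Q$. Here we mark the proper ancestors of $F$ in the search tree.

\subsection{Query}
We evaluate $O(1)$ structures and return the least result. Each result is an upper bound, so it suffices that one is exact. First evaluate the root structure. It is exact unless $P$ avoids $Y_F$ for the root $F$ of $T^*$, which we now assume.

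Let $Q$ be the heavy path that contains the highest face of $\mathcal S$. Let $Q_0$ be the one that contains the nearest common ancestor of $F_u$ and $F_v$. Either $Q=Q_0$, or Lemma~\ref{Lem:Locate} for $Q_0$ outputs a face of $Q$. So we have $O(1)$ candidates for $Q$. We process each as follows, and we analyze the correct one.

Evaluate the bottom structure of $Q$. Since $\mathcal S\subseteq R(Q)$, we may assume that $P$ avoids $Y_F$ for the lowest face $F$ of $Q$. Find the lowest ancestors of $F_u$ and $F_v$ on $Q$, and let $F'$ be their nearest common ancestor in the search tree. The subpath $\mathcal S\cap Q$ contains both of them and hence $F'$. Let $F$ be the face of this subpath that is highest in the search tree. Then $F\in\mathcal S\subseteq R(F)$, so $D(R(F),F)$ is exact by~\eqref{eq:Tripod}.

Either $F=F'$, or $F$ is a proper ancestor of $F'$ in the search tree. On each side of $I(F')$, these ancestors become higher as we move away along $Q$. So in the second case, $F$ is the last marked face in $\mathcal S$ on one of the two paths prepared for $F'$. Lemma~\ref{Lem:Locate} gives $O(1)$ candidates, and we evaluate their structures and that of $F'$.

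\subsection{Bounding space and query time}\label{subsec:ExactBounds}
Each vertex is a terminal in $O(L^2)$ structures. It stores its index in each, addressed by the depth of the heavy path and the depth in the search tree. The total space is a small number of bits per vertex.

A query spends $O(1)$ time and $O(1)$ searches at each of $O(L/\log t)$ nodes of interval trees. Searches always return the correct result, so the searches made do not depend on the fingerprints. Let $j=\lceil L/\log^2t\rceil$. Different nodes have independent fingerprints. The probability that $j$ or more nodes have a slow search is therefore at most
\[
2^{O(L)}\big(O(2^{-t/2})\big)^{j}\le2^{-3L},
\]
since $t/\log^2t$ exceeds any constant for large $n$. There are at most $2^{2L}$ queries, so we can fix fingerprints for which every query has fewer than $j$ such nodes. Their cost is $O(L/\log t)$. As $\log t=\Theta(\log\log n)$, Lemma~\ref{Lem:Exact} follows.

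\section{Obtaining the approximate distance}\label{sec:Approx}
We now prove the first part of Theorem~\ref{Thm:Main}. It suffices to obtain stretch $1+O(\epsilon)$. We begin with a standard reduction to integer weights.
\begin{lemma}\label{Lem:Scale}
For a planar graph with $k=O(n)$ vertices, a structure of $O(k)$ words reduces a distance query, in $O(1)$ time and with stretch $1+\epsilon$, to a query in a planar graph with $O(k)$ vertices and positive integer weights at most $(k/\epsilon)^{O(1)}$.
\end{lemma}
\begin{proof}
Contract edges of weight $0$, and let $M$ be the least power of two that is at least $2k/\epsilon$. Form $G_i$ by deleting the edges of weight at least $M^{i+2}$, contracting those of weight less than $M^{i-1}$, rounding the other weights up to multiples of $M^{i-1}$, and dropping isolated vertices. Each edge occurs in at most three of the $G_i$. Divide the weights of $G_i$ by $M^{i-1}$, and join all components of all $G_i$ by bridges.

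For $u\ne v$, let $i$ be least such that edges of weight less than $M^{i+1}$ connect them. Then $M^i\le d(u,v)<M^{i+2}$. Their distance in $G_i$, before the division, differs from $d(u,v)$ by at most $kM^{i-1}\le\epsilon d(u,v)/2$. We return it plus $kM^{i-1}$. The distinct components formed by edges of weight less than $M^j$, over all $j$, form a tree of size $O(k)$. The nearest common ancestor of $u$ and $v$ gives $i$. The vertex of $G_i$ that contains $u$ is its child or grandchild in the direction of $u$, and likewise for $v$.
\end{proof}
By the lemma, we may assume that $G$ has positive integer weights at most $n^{O(1)}$. Let $q$ be the least power of two that is at least $2/\epsilon$, and let $r=(q\log n)^{c'}$ for a large constant $c'$. There is a set $B$ of $O(n/\sqrt r)$ vertices such that each component of $G-B$ has at most $r$ vertices~\cite{Frederickson}.

To each component, we apply Lemma~\ref{Lem:Scale} and then Lemma~\ref{Lem:Exact}, with $L=\Theta(\log r)=\Theta(\log(1/\epsilon)+\log\log n)$. This handles the queries with a shortest path that avoids $B$, in the time stated in the theorem. The space is $O(n)$ words and $O(n(tL)^c)$ bits, where $c\ge1$ is independent of $\gamma$. With $\gamma=1/(4c)$, this is within the stated bound. We handle paths that meet $B$ with $O(n)$ further words and $O(1)$ time, and we return the smaller estimate.

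\subsection{Preprocessing}
Triangulate $G$, take a shortest path tree $T$ with root $s$, and assign faces $F_u$ as before. Store the $8$-approximate oracle of Le and Wulff-Nilsen~\cite{LW}, which has space $O(n)$ and query time $O(1)$.

A \emph{scale} is one of the $O(\log n)$ relevant powers $\Delta$ of $q$; put $\delta=\Delta/q^2$. The \emph{window} $(\Delta,j)$ is the set of vertices $z$ with $j\Delta\le d_G(s,z)<(j+5)\Delta$. For each window that meets $B$, mark the faces $F_b$ of its vertices $b\in B$. Split $T^*$ recursively by deleting an edge that balances the marked faces, until each part has one. The recursion tree has height $O(\log n)$ and size linear in the number of marks.

The \emph{portals} of a leaf are the corners of its marked face. For an inner node, consider the two root paths to the ends of its deleted edge. Its portals are $O(q^2)$ vertices on these paths such that every vertex of the window on them is within distance $\delta$ of a portal. The \emph{profile} of a vertex at a node lists its distances to the portals of the node and of all its ancestors. Distances are rounded up to multiples of $\delta$, and those above $2\Delta$ are replaced by $\infty$.

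A profile is determined by membership in $O(q^4\log n)$ balls. The balls of a planar graph have VC-dimension at most four~\cite{CEV}; this extends to integer weights by subdividing edges. The dual set system then has bounded VC-dimension as well, so any $m$ balls divide the vertices into $m^{O(1)}$ classes~\cite[Chapter 10]{Matousek}. Thus each node has $(q\log n)^{O(1)}$ profiles. For each pair of them, we store the least sum of their entries at a common portal. For each profile at a leaf, we store its restriction to each ancestor.

The \emph{handle} of a vertex $z$ in a window that contains it consists of the leaf containing $F_z$ and the index of the profile of $z$ there. A vertex of $B$ stores all its handles. Any other vertex $z$ stores its $O(1)$ handles for the scales with $d_G(z,B)\le\Delta<q^2d_G(z,B)$. Every vertex stores its distance from $s$, a nearest vertex of $B$, and the distance to it. The space is $O(n)+|B|(q\log n)^{O(1)}$, which is $O(n)$ for $c'$ large enough.

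\subsection{Query}
Let $d=d_G(u,v)>0$. The $8$-approximate oracle gives a scale with $d\le\Delta<8qd$, so $\delta=O(\epsilon d)$. Let $u'$ be the stored nearest vertex of $B$ if $d_G(u,B)\le\delta$, and let $u'=u$ otherwise. Define $v'$ likewise. Look up their handles in the window $(\Delta,\lfloor d_G(s,u')/\Delta\rfloor-2)$. If one is missing, the estimate is $\infty$. Otherwise restrict the two profiles to the nearest common ancestor $\nu$ of their leaves. The estimate is the value stored for this pair, plus $d_G(u,u')+d_G(v,v')$. It is at least $d$.

Suppose that a shortest $uv$-path contains a vertex $b\in B$. Extend it to a walk from $u'$ to $v'$ of length at most $d+2\delta\le3\Delta/2$. The walk lies in the window. Both handles exist, since $u$ and $v$ are within distance $\Delta$ of $B$. If $F_{u'},F_{v'},F_b$ are in one leaf, then $b$ is a portal of $\nu$. Otherwise the highest node that separates two of these faces is $\nu$ or an ancestor, and the walk meets its fundamental cycle. In both cases, the walk passes within $\delta$ of a portal listed in the profiles at $\nu$, and both entries for this portal are finite. The estimate is at most $d+8\delta=(1+O(\epsilon))d$. This completes the proof of Theorem~\ref{Thm:Main}.

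\section{The Lower Bound}\label{sec:Lower}
We prove Theorem~\ref{Thm:Lower} by encoding independent bits in a grid, so that a distance reveals the sum of one bit from each of $d$ levels. Let $b=\lceil\log n\rceil^6$. Let $d$ be the largest integer with $b^{c''d}\le1/\epsilon$, for a large constant $c''$, and put $M=b^d$. We may assume $d\ge1$, and we must show that $\Omega(d)$ probes are needed.

\subsection{The graph}
A \emph{layer} of level $j$ is a sequence of $b^j$ columns with \emph{thresholds} $0,M/b^j,2M/b^j,\dots$. A \emph{block} of level $0$ is empty. A block of level $j$ consists of an opening layer of level $j$, then $b$ blocks of level $j-1$, and then a closing layer of level $j$. The block of level $d$ has $W=2dM$ columns.

The vertices are the pairs $(i,h)$ with $0\le i\le W$ and \emph{height} $0\le h\le M+W$. Column $i$ has flat edges $(i-1,h)(i,h)$ of weight $\Lambda=4W^2M$. It has rising edges $(i-1,h)(i,h+1)$ of weight $\Lambda+3W\theta$ plus a \emph{noise} in $\{-1,0,1\}$, where $\theta$ is its threshold. The graph is planar. Its distances are $M^{O(1)}$, so for large $c''$ a $(1+\epsilon)$-approximation determines them exactly.

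A query is a triple $(x,y,p)$ of integers in $[0,M)$. Its path starts at height $x$, at the position of block number $y$ of level $0$. It moves right to $i=W$ and rises exactly in the columns with threshold at most $p$. This is the shortest path between its ends. A path with more edges is longer by the choice of $\Lambda$. Any other path rises in a set of columns of the same size with a larger sum of thresholds, and the factor $3W$ outweighs the noise. In a layer of level $j$, the path rises in the first $\pi=1+\lfloor p/b^{d-j}\rfloor$ columns. The number $\pi$ encodes the first $j$ base-$b$ digits of $p$, and it determines all rises within a block of level $j$.

The input has a bit $\xi(K,h,\pi)$ for each block $K$ of level $j\ge1$, each height $h$, and $1\le\pi\le b^j$. Let $\xi=0$ for other arguments. A path that enters the closing layer of $K$ at height $h$ and rises in its first $\pi$ columns should collect noise $\xi(K,h,\pi)$ there. We achieve this by giving its $\pi$th rising edge the noise $\xi(K,h,\pi)-\xi(K,h,\pi-1)$; different pairs $(h,\pi)$ give different edges. In the same way, we make a path collect $-\xi(K,h',\pi)$ in the opening layer. Here $h'$ is the height at which it will enter the closing layer, which is determined by $\pi$ and the height at which it enters $K$.

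The noise cancels in every block that the path traverses completely. So the answer to a query reveals the sum of $d$ bits, one from each block of positive level that contains its start. Define the \emph{tail} of a level-$j$ bit $\xi(K,h,\pi)$ to consist of $K$, $h$, and the first $j-1$ digits encoded by $\pi$. The level-$j$ tail of a query is determined by $x$, $y$, and the first $j-1$ digits of $p$. Digit $j$ then selects one of the $b$ bits with that tail.

Take $m=\Theta(n/(dM)^2)$ copies of the grid with independent bits, join them by bridges, and pad to $n$ vertices. Queries and tails now also specify a copy.

\subsection{The counting argument}
Suppose that an oracle uses $S$ cells, where $n\le S\le n\log^{O(1)}n$, and $1\le\tau\le\eta d$ probes, for a sufficiently small constant $\eta>0$. Let $k=\lfloor mM^2/(2bd)\rfloor$. Then $S/k=b^{O(1)}$.

A random query has a given level-$j$ tail with probability at most
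\[
\frac1m\cdot\frac{b^j}{M}\cdot\frac1{b^{j-1}}\cdot\frac1M=\frac b{mM^2}.
\]
The four factors come from the copy, $y$, $p$, and $x$. Call a sequence of $k$ queries \emph{good} if their tails are distinct at every level. Choosing the queries one by one shows that a random sequence is good with probability at least $2^{-k}$. So we can fix the copy, $x$, and $y$ of each query such that at least $2^{-k}b^{dk}$ choices of $(p_1,\dots,p_k)$ are good.

Fix any input. Each sequence is answered from a set of $k\tau$ cells, and there are at most $(eS/k)^{k\tau}=b^{O(k\tau)}$ such sets. Hence one set $\Gamma$ answers at least $b^{dk/2}$ good sequences. Consider all queries that probe only $\Gamma$, and let $E$ be the largest number of bits of a single level that occur in their sums. Choose the digits of a good sequence answered by $\Gamma$ level by level. At each level, the $k$ tails are already determined and distinct. The numbers of available digits therefore sum to at most $E$, and their product is at most $(E/k)^k$. It follows that $(E/k)^{dk}\ge b^{dk/2}$, so $E\ge k\sqrt b\ge k\log^3n$.

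Now encode the input. Write down the addresses and contents of $\Gamma$, using $O(k\tau\log n)=O(k\log^2n)$ bits. From these, a decoder finds all queries that probe only $\Gamma$, their answers, and the positions of the $E$ bits on the first level that attains $E$. Then write down all other input bits. Each of the $E$ bits is the only unknown term in a known sum, so it can be recovered. Every input is thus encoded with fewer bits than its length, which is impossible. This proves Theorem~\ref{Thm:Lower}.

\section{Concluding Remarks}\label{sec:Concl}
For oracles of size $n\log^{O(1)}n$ in undirected planar graphs, the query time is $\Theta(1+\log(1/\epsilon)/\log\log n)$ for $n^{-O(1)}\le\epsilon<1$, and $\Theta(\log n/\log\log n)$ for exact distances.

We have not determined the optimal space when $\epsilon$ is very small. In particular, we do not know whether an exact oracle can have both linear space and optimal query time. We have also not tried to optimize the constant $c$ or the preprocessing time. Finally, Sections~\ref{sec:PhaseI} and~\ref{sec:Exact} rely on two shortest paths meeting in a single subpath. This fails in digraphs, so the same query time there would need a different argument.

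\end{document}
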